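\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\lambda}
\newcommand{\ii}{{\rm i}}
\newcommand{\omr}{\omega_{\rm r}}
\newcommand{\oms}{\omega_{\rm s}}
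\newcommand{\sess}{\sigma_{\rm ess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Surface instability of rotating stars]{Essential spectrum and surface instability\\ of differentially rotating stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euler--Poisson equations linearized at a differentially rotating gaseous star surrounded by vacuum. This is a non-self-adjoint system of mixed order which is singular at the stellar surface. For arbitrary three-dimensional perturbations we determine the essential growth rate of the evolution group and, if the angular velocity has no zeros, its entire essential spectrum at all but countably many times. The growth rate is the larger of two numbers. One is local and corresponds to the criteria of Solberg, H{\o}iland and Cowling. The other is caused by the surface and is given by an explicit differential equation on the half-line. For isentropic stars the growth rate vanishes exactly when Rayleigh's criterion holds. For stratified stars the classical criteria are not sufficient: there are exponentially unstable stars with arbitrarily slow and nearly rigid rotation which satisfy the Schwarzschild and Solberg--H{\o}iland criteria and have arbitrarily large Richardson number.
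\end{abstract}

\maketitle

\section{Introduction}

Stellar oscillations are one of the main physical sources of singular matrix differential operators of mixed order. The coefficients of the linearized equations degenerate at the surface of the star, and differential rotation makes the problem non-self-adjoint. A computation of normal modes can establish stability only if the essential spectrum of the evolution group lies on the unit circle. In practice one relies here on local conditions, chiefly the Solberg--H{\o}iland criterion, which was derived for axisymmetric perturbations, see \cite{Tas}.

For matrices of ordinary differential operators the essential spectrum has two parts. The regular part reflects a loss of Douglis--Nirenberg ellipticity, see Atkinson, Langer, Mennicken and Shkalikov \cite{ALMS}. The singular part is produced at the ends of the interval. It was described for symmetric operators in \cite{ILLT,IST} and for non-self-adjoint ones by Ibrogimov \cite{Ibr}, whose paper is our starting point. We ask whether the full three-dimensional stellar problem has a singular part, and whether that part can be unstable when the regular part is not.

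Operator theoretic settings for differentially rotating stars were developed by Dyson and Schutz \cite{DS} and Beyer \cite{Bey}. For a fixed azimuthal wave number $m$, Faierman, Lifschitz, Mennicken and M\"oller \cite{FLMM} and Faierman and M\"oller \cite{FM} computed parts of the essential spectrum. Lin and Wang \cite{LW} obtained sharp stability results for axisymmetric perturbations of barotropic stars. Rigidly rotating truncated planets were treated by de Hoop, Holman and Iantchenko \cite{HHI}; see also Makino \cite{Mak}. Results for fixed $m$ do not control the evolution of a differentially rotating star, because the Doppler shift is unbounded in $m$. The short-wave method of Lifschitz and Hameiri \cite{LH}, applied to stars in \cite{LL}, gives sufficient conditions for instability. Matching upper bounds were proved by Vishik \cite{Vis} and Shvydkoy \cite{Shv} for incompressible flows and related equations, in the absence of boundaries and of sound waves.

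We show that the evolution group $T(t)$ of the star satisfies
\[
r_{\rm ess}(T(t))={\rm e}^{t\max\{\omr,\oms\}},\qquad t>0,
\]
and that its essential spectrum is typically a full annulus (Theorem~\ref{thm:main}). The regular exponent $\omr$ is read off from the coefficients. The singular exponent $\oms$ comes from those latitudes at which the angular velocity of the surface is stationary. For a large class of stars, including all isentropic ones, the Solberg--H{\o}iland criterion turns out to be necessary and sufficient for both exponents to vanish. In general it is not sufficient. Rotation that is constant on isobars, the usual assumption in stellar evolution theory, can give $\omr=0<\oms$ however weak the shear is (Example~\ref{ex:shell}). Both the formula and this instability appear to be new.

The instability is driven by over-reflection of trapped waves at corotation. This mechanism is known from accretion tori \cite{NGG}. Related instabilities were found by numerical and formal methods for a stratified shear flow above a rigid wall \cite{PMS} and for a viscous liquid in a spherical shell \cite{BR}. Our upper bound rests on a wave action identity for the Schur complement, which disposes of the sound waves, and on Kelvin's observation that shear translates the wave number, combined with weights of Agmon type.

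Section 2 introduces the operator and its Schur complement. Sections 3 and 4 construct the singular and the regular part, and Section 5 shows that there is no other source of growth. Section 6 analyses the half-line equation. The main result and two examples are in Section 7.

We use cylindrical coordinates $(r,\varphi,x_3)$ with frame $(e_r,e_\varphi,e_3)$. Vectors orthogonal to $e_\varphi$ are called meridional, and axisymmetric sets are identified with their meridional sections. The dot product is bilinear, $(a\otimes b)v:=(b\cdot v)a$, and the real part of a matrix is its Hermitian part. By $\sess(T)$ we mean the set of $\la$ for which $T-\la$ is not Fredholm, and $r_{\rm ess}(T)$ is its radius. The letters $c$, $C$ denote positive constants. Indices of sequences are often omitted.

\section{The linearized Euler--Poisson system and associated\\ Schur complement}

We consider an ideal gas with adiabatic exponent $1+1/\alpha$, where $\alpha\ge1$. We write its pressure as $\Pi^{\alpha+1}/(\alpha+1)$ and its density as $\rho=\Pi^\alpha/\Theta$, so that $\Theta$ is an increasing function of the entropy. With $\cN:=(-\Delta)^{-1}$ on $\RR^3$, the equations of motion are
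\begin{gather*}
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\Theta\nabla\Pi=\nabla\cN\rho,\\
\partial_t\Theta+\mathbf u\cdot\nabla\Theta=0,\qquad
\partial_t\Pi^\alpha+\operatorname{div}(\Pi^\alpha\mathbf u)=0 .
\end{gather*}
A rotating star is a stationary solution with $\mathbf u=r\Omega e_\varphi$ and a physical vacuum boundary.

\begin{ass}\label{ass:A}
The domain $G\subset\RR^3$ is bounded, axisymmetric and of class $C^2$. The functions $\Pi\in C^2(\overline G)$ and $\Theta,\Omega\in C^1(\overline G)$ are real and axisymmetric, with $\Theta>0$ on $\overline G$, $\Pi>0$ in $G$, and $\Pi=0$, $\nabla\Pi\ne0$ on $\partial G$. Moreover,
\begin{equation}\label{equil}
\Theta\nabla\Pi-\Omega^2re_r=\nabla\cN\rho\quad\text{in }G .
\end{equation}
\end{ass}

This assumption is in force throughout. The squared buoyancy frequency and the H{\o}iland matrix, which acts on meridional vectors, are
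\[
N^2:=-\nabla\Pi\cdot\nabla\Theta,\qquad
M:=4\Omega^2e_r\otimes e_r+re_r\otimes\nabla\Omega^2-\nabla\Pi\otimes\nabla\Theta .
\]
Taking the curl of \eqref{equil} shows that $M$ is symmetric. The Schwarzschild criterion is $N^2\ge0$ and the Solberg--H{\o}iland criterion is $M\ge0$. Let $\omega_0(x)$ be the least $\omega\ge0$ with $M(x)+\omega^2\ge0$. The \emph{regular exponent} $\omr$ is the least $\omega\ge0$ such that
\begin{equation}\label{omr}
M+\omega^2\ge0\ \text{ on }\overline G,\qquad N^2+\omega^2\ge0\ \text{ on }\{r\nabla\Omega=0\}.
\end{equation}
The second condition corresponds to Cowling's criterion \cite{Cow}.

Put $w:=\Pi^\alpha$ and $w_1:=\alpha\Pi^{\alpha-1}$. The perturbations $U=(v,\theta)$ of $(\mathbf u,\Theta)$ and $q$ of $\Pi$ are taken in the energy space
\[
\cH:=L^2(G,\rho\,dx;\CC^4)\oplus L^2(G,w_1dx).
\]
Let $D$ be the closure of $q\mapsto(\Theta\nabla q,0)$, $q\in C_0^\infty(G)$, as an operator from the second summand to the first. Since $\alpha\ge1$, a logarithmic cut-off shows that its domain $W$ contains $C^1(\overline G)$, so no boundary condition is imposed. We have $D^*U=-w_1^{-1}\operatorname{div}(wv)$. Define
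\[
V(v,\theta):=\bigl(2\Omega e_3\times v+(r\nabla\Omega\cdot v)e_\varphi+\theta\nabla\Pi,\ \nabla\Theta\cdot v\bigr).
\]
Let $\cH_m$ and $W_m$ consist of the elements whose cylindrical components are proportional to ${\rm e}^{\ii m\varphi}$. On $\cH_m$ the linearized equations for $u=(U,q)$ read
\begin{equation}\label{lin}
\partial_tu+\ii m\Omega u+\begin{pmatrix}V&D\\-D^*&0\end{pmatrix}u=\mathcal Ku,
\end{equation}
where $\mathcal Ku:=(\nabla\cN(w_1q/\Theta-w\theta/\Theta^2),0,0)$. The generator is skew-adjoint up to terms bounded uniformly in $m$. Hence \eqref{lin} defines a $C_0$-group $T(t)$ on $\cH=\bigoplus_m\cH_m$. Let $T_0(t)$ be the group obtained by omitting $\mathcal K$. As $\mathcal K$ is compact on $\cH$, Duhamel's formula shows that $T(t)-T_0(t)$ is compact. We are thus led to the operators
\[
\cA=\cA_m(\la):=\begin{pmatrix}z+V&D\\-D^*&z\end{pmatrix}\ \text{ in }\cH_m,\qquad z:=\la+\ii m\Omega .
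\]

The matrix $V$ is off-diagonal with respect to the splitting of $U$ into the meridional velocity and $(v_\varphi,\theta)$, and the meridional block of $V^2$ is $-M$. Thus $\det(z+V)=\det(z^2+M)\neq0$ for $\Re z>\omega_0(x)$. The velocity block of $(z+V)^{-1}$ is $Q=Q(x,z):=R^{-1}$, where
\[
R:=z+2\Omega\,e_3\times{}+re_\varphi\otimes\nabla\Omega-z^{-1}\nabla\Pi\otimes\nabla\Theta .
\]
The meridional block of $Q$ is $z(z^2+M)^{-1}$. The Schur complement of $\cA$ is the form
\[
\fs(q,\phi):=\int_G\bigl(w\Theta\,Q\nabla q\cdot\nabla\bar\phi+w_1zq\bar\phi\bigr),\qquad q,\phi\in W_m .
\]
We set
\[
\|q\|_z^2:=\int_G\bigl(w\Theta|\nabla q/z|^2+w_1|q|^2\bigr),\qquad
\fr(\phi):=\sup_{\|q\|_z=1}|\fs(q,\phi)| .
\]

In all estimates for $\cA$ and $\fs$, the number $\Re\la$ ranges over a compact subset of $(\omr,\infty)$, and the constants are independent of $m$ and $\Im\la$. In particular, $|z+V|\le C|z|$ and $|(z+V)^{-1}|\le C/|z|$. Since $|mq|\le r|\nabla q|$, every axisymmetric Lipschitz function $\chi$ satisfies
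\begin{equation}\label{mult}
\|\chi q\|_z\le C\sup\bigl(|\chi|+|\nabla\chi|/|m|\bigr)\|q\|_z,\qquad m\ne0 .
\end{equation}
Up to a constant factor, it therefore suffices in $\fr(\phi)$ to use test functions supported within distance $O(1/|m|)$ of the support of $\phi$.

\begin{lemma}
For all $\eta\in\CC^3$,
\begin{equation}\label{pointwise}
|z|^2\Re(Q\eta\cdot\bar\eta)\ge c|\eta|^2-C|r\nabla\Omega|^2|\eta_\varphi|^2 .
\end{equation}
Consequently,
\begin{equation}\label{garding}
\Re\fs(q,q)\ge c\|q\|_z^2-C\int_Gw|mq/z|^2,\qquad q\in W_m .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta=\Re z$. The matrix $H:=|z|^2\Re Q=|z|^2Q(\Re R)Q^*$ is bounded. Its meridional block has the eigenvalues $\delta|z|^2(|z|^2+\kappa)/|z^2+\kappa|^2\ge c$, where $\kappa$ runs through the eigenvalues of $M$. Hence $H\eta\cdot\bar\eta\ge c|\eta|^2-C|\eta_\varphi|^2$.

Where $r\nabla\Omega=0$, the matrix $\nabla\Pi\otimes\nabla\Theta$ is symmetric with eigenvalues $0,0,-N^2$, so that $\Re R\ge\delta(1-\omr^2/\delta^2)$. Thus $H\ge c$ on a neighbourhood of this set which does not depend on $z$. Outside that neighbourhood $|r\nabla\Omega|\ge c$.
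\end{proof}

For $u=(U,\phi)\in\cH_m$ with $\phi\in W_m$, we understand
\[
\cA^*u=\bigl((\bar z+V^*)U-D\phi,\ D^*U+\bar z\phi\bigr)
\]
weakly, its second component being a functional on $(W_m,\|\cdot\|_z)$. Let $\|\cdot\|_-$ be the norm of the first component plus the dual norm of the second. If the first component is $F_1$, the second is $q\mapsto\overline{\fs(q,\phi)}+\langle F_1,(z+V)^{-1}Dq\rangle$. Hence
\begin{equation}\label{equiv}
\begin{gathered}
\fr(\phi)\le C\|\cA^*u\|_-,\\
\|u\|\le C(\|\phi\|_z+\|\cA^*u\|_-),\qquad
\|\phi\|_z\le C(\|u\|+\|\cA^*u\|_-),
\end{gathered}
\end{equation}
and $\|\cA^*u\|_-=\fr(\phi)$ if $U=(\bar z+V^*)^{-1}D\phi$.

\begin{lemma}\label{lem:schur}
For $\Re\la>\omr$, the operator $\cA$ is Fredholm of index zero. Along any sequence $(m_n,\la_n)$ with $\Re\la_n\to\delta>\omr$,
\[
\inf_{\|u\|=1}\|\cA u\|\to0\quad\Longleftrightarrow\quad\inf_{\|\phi\|_z=1}\fr(\phi)\to0 .
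\]
\end{lemma}

\begin{proof}
The equation $\cA(U,q)=(F_1,F_2)$ is equivalent to $U=(z+V)^{-1}(F_1-Dq)$ together with
\begin{equation}\label{schur}
\fs(q,\phi)=\langle(z+V)^{-1}F_1,D\phi\rangle+\langle F_2,\phi\rangle,\qquad\phi\in W_m .
\end{equation}
Every bounded antilinear functional on $W_m$ occurs on the right. The embedding $W_m\subset L^2(G,w\,dx)$ is compact, by Rellich's theorem and because $w/w_1\to0$ at $\partial G$. By \eqref{garding}, the form $\fs$, and with it $\cA$, is Fredholm of index zero.

In particular, $\cA$ and $\cA^*$ have the same lower bound, and ``$\Rightarrow$'' follows from \eqref{equiv}. Conversely, suppose that $\|\cA^{-1}\|\le C$. Given $\phi$, solve \eqref{schur} with $F_1=(z+V)D\phi/|z|^2$ and $F_2=\phi$. Then $\|q\|_z\le C\|\phi\|_z$ and $\fs(q,\phi)=\|\phi\|_z^2$, so $\fr(\phi)\ge c\|\phi\|_z$.
\end{proof}

\begin{definition}
For $\delta>\omr$, a \emph{$\delta$-sequence} is a sequence $(m_n,\la_n,\phi_n)$ with $\phi_n\in W_{m_n}$ and
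\[
\Re\la_n\to\delta,\quad|m_n|+|\la_n|\to\infty,\quad\|\phi_n\|_z=1,\quad\fr(\phi_n)\to0 .
\]
By $\Lambda$ we denote the set of real parts of those $\mu\in\CC$ for which there are $x\in\overline G$ and unit vectors $u_m\in\cH_m$ with $\cA_m(\mu-\ii m\Omega(x))u_m\to0$ as $m\to+\infty$.
\end{definition}

By Lemma~\ref{lem:schur}, there is no $\delta$-sequence with $\delta>\|V\|$.

\section{Essential spectrum due to the singularity at the surface}

\subsection{The half-line problem}
Let $\nu$ be the inner unit normal of $\partial G$ and $\tau:=\nu\times e_\varphi$. The set of \emph{critical latitudes} is
\[
\cC:=\{x\in\partial G:\ r\nabla\Omega\ne0,\ \tau\cdot\nabla\Omega=0\}.
\]
At $x_0\in\cC$ we introduce the numbers
\[
S:=r\,\nu\cdot\nabla\Omega\ne0,\quad f:=2\Omega\,e_3\cdot\nu,\quad
\zeta:=S+2\Omega\,e_3\cdot\tau,\quad P:=N^2-S\zeta .
\]
The symmetry of $M$ means that
\begin{equation}\label{wind}
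|\nabla\Pi|\,\tau\cdot\nabla\Theta=fS .
\end{equation}
In the frames $(\tau,\nu)$ and $(e_\varphi,\tau,\nu)$, respectively, we obtain
\begin{equation}\label{MR}
M=\begin{pmatrix}f^2&-f\zeta\\-f\zeta&\zeta^2+P\end{pmatrix},\qquad
R=\begin{pmatrix}z&-f&\zeta\\f&z&0\\S-\zeta&-fS/z&z+N^2/z\end{pmatrix}.
\end{equation}
For $\xi\in\RR$ and $y>0$, put $k:=\sqrt{1+\xi^2}$, $z:=\mu+\ii Sy$ and $d:=z^2+f^2$, and consider
\begin{equation}\label{ode}
\psi''-\Bigl(\frac\alpha y+\frac{2\ii Sf^2}{zd}\Bigr)\psi'
=\Bigl(\frac{k^2(z^2+P)+S\zeta}{d}+\frac{\xi^2\zeta^2z^2}{d^2}-\frac{\ii\alpha\zeta z}{yd}\Bigr)\psi .
\end{equation}

\begin{definition}
A number $\mu$ with $\Re\mu>\omega_0(x_0)$ is a \emph{surface eigenvalue} at $(x_0,\xi)\in\cC\times\RR$ if \eqref{ode} has a bounded solution $\psi\ne0$ on $(0,\infty)$ with $\psi=O(y^{\alpha+1})$ as $y\to0$. The \emph{singular exponent} $\oms$ is the supremum of the real parts of all surface eigenvalues, and $\oms:=0$ if there are none.
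\end{definition}

Let $\cW$ be the completion of $C_0^\infty(0,\infty)$ in the norm with square $\int y^\alpha(1+y)^{-1}(|q'|^2+|q|^2)$. With $\nabla_\xi q:=(\ii q,\ii\xi q,q')$, define the bounded form
\[
\fs_{\xi,\mu}(q,\phi):=\int_0^\infty y^\alpha\,Q(x_0,\mu+\ii Sy)\nabla_\xi q\cdot\overline{\nabla_\xi\phi}\,dy,\qquad q,\phi\in\cW .
\]
For $q$ of bounded support, integration by parts gives
\begin{equation}\label{hardy}
\alpha\int y^{\alpha-1}|q|^2\le2\int y^\alpha|qq'| .
\end{equation}

\begin{lemma}\label{lem:half}
For $\Re\mu>\omega_0(x_0)$, the form $\fs_{\xi,\mu}$ is Fredholm of index zero. It is invertible unless $\mu$ is a surface eigenvalue at $(x_0,\xi)$. In that case $\fs_{\xi,\mu}(\cdot,\phi_0)=0$ for some $\phi_0\ne0$ such that $\phi_0$ and $\phi_0'$ decay exponentially.
\end{lemma}

\begin{proof}
We have $Q=z^{-1}+O(|z|^{-2})$ and $Q_{33}=zd/\det(z^2+M)\ne0$. Multiplication by $a:=((1+y)Q_{33})^{-1}$ is an automorphism of $\cW$. The form $\fs_{\xi,\mu}(aq,\phi)$ differs from $\int y^\alpha(1+y)^{-1}(q'\bar\phi'+k^2q\bar\phi)$ by terms which contain an undifferentiated factor and have coefficients $O(y^\alpha(1+y)^{-2})$. These terms are compact by Rellich's theorem and \eqref{hardy}. This proves the first claim.

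An element $q$ of the kernel is a solution of
\[
Rv=-\nabla_\xi q,\qquad(y^\alpha v_3)'=-\ii y^\alpha(v_1+\xi v_2).
\]
Eliminate $v_1,v_2$ by the first two rows of $R$, and write $y^\alpha v_3=g\psi$ and $q=gz\eta$ with $g:=\exp(-\ii\xi f\zeta\int_0^yd^{-1})$. The result is
\[
\psi'=\frac{\ii\zeta z}{d}\psi-\frac{k^2z^2}{d}y^\alpha\eta,\qquad
\eta'=-\frac{\ii\zeta z}{d}\eta-\Bigl(1+\frac{\zeta^2}{d}+\frac P{z^2}\Bigr)y^{-\alpha}\psi .
\]
The last bracket equals $\det(z^2+M)/(z^2d)\ne0$, and elimination of $\eta$ gives \eqref{ode}. The exponents of \eqref{ode} at $0$ are $0$ and $\alpha+1$. The solution with exponent $\alpha+1$ gives a function $q$ that is smooth up to $0$. All other solutions give $|q'|\asymp y^{-\alpha}$, which is excluded in $\cW$. At infinity the solutions behave like ${\rm e}^{\pm ky}$ times powers of $y$. The same is true for the adjoint equation, which has rational coefficients and the form $\phi''+O(1/y)\phi'=(k^2+O(1/y))\phi$.
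\end{proof}

For $\Re\mu>\|V\|$ the form has positive real part and is therefore invertible. So $\oms<\infty$, and for each $\xi$ the surface eigenvalues are isolated. By the operator version of Rouch\'e's theorem \cite[Section XI.9]{GGK}, they persist under small changes of $\xi$.

\subsection{Freezing the coefficients}\label{sub:freeze}
Near $x_0\in\cC$ we use the meridional coordinates $y_1:=(x-x_0)\cdot\tau(x_0)$ and $y_2:=\Pi/|\nabla\Pi(x_0)|$. For $m,\ell\ge1$ and a surface point $(y_*,0)$, put
\[
(X,Y):=\frac m{r(x_0)}(y_1-y_*,y_2),\qquad\mu:=\la+\ii m\Omega(y_*,0),
\]
and let $B_\ell$ be the box $\{|X|\le\ell,\ 0\le Y\le\ell\}$. Fix a common modulus of continuity $\varepsilon(s)\ge s$ of $V$ and $\nabla\Omega$, and write $\varepsilon:=\varepsilon(|y_*|+\ell/m)$. Then
\begin{equation}\label{zbox}
z=\mu+\ii SY+O(\ell\varepsilon)\quad\text{in }B_\ell .
\end{equation}
With $\nabla^0q:=(\ii q,\partial_Xq,\partial_Yq)$, define on the half-plane
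\[
\fs^0_\mu(q,\phi):=\iint Y^\alpha Q(x_0,\mu+\ii SY)\nabla^0q\cdot\overline{\nabla^0\phi},\qquad
\|q\|_0^2:=\iint\frac{Y^\alpha|\nabla^0q|^2}{(1+Y)^2}.
\]
Let $\mu$ stay in a compact subset of $\{\Re\mu>\omr\}$ and let $\ell^3\varepsilon$ be small. After multiplying $\fs$ and $\|\cdot\|_z^2$ by a common positive factor, we have for $q,\phi$ supported in $B_\ell$
\begin{equation}\label{freeze}
\|q\|_z\asymp\|q\|_0,\qquad|\fs(q,\phi)-\fs_\mu^0(q,\phi)|\le C\ell^3\varepsilon\|q\|_0\|\phi\|_0 .
\end{equation}
Indeed, $w$ is a constant multiple of $Y^\alpha$, and $|z|\asymp1+Y\le2\ell$. Freezing changes $Q$ by $O(\ell\varepsilon/|z|^2)$, and it changes $\Theta$ and the metric coefficients by factors $1+O(\varepsilon)$. The terms containing $w_1$ carry an extra factor $1/m\le\varepsilon$ and are estimated by \eqref{hardy}. The Fourier transform in $X$ decomposes $\fs^0_\mu$ into the forms $\fs_{\xi,\mu}$.

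\begin{theorem}\label{thm:sing}
If $\mu$ is a surface eigenvalue with $\Re\mu>\omr$, then $\Re\mu\in\Lambda$.
\end{theorem}

\begin{proof}
Take $y_*=0$, $\la=\mu-\ii m\Omega(x_0)$ and $\phi:=\chi(X/\ell)\chi(Y/\ell){\rm e}^{\ii\xi X}\phi_0(Y)$. Here $\phi_0$ is given by Lemma~\ref{lem:half}, and $\chi\in C_0^\infty(-\frac12,\frac12)$ equals $1$ near $0$. Only terms with a derivative on a cut-off contribute to $\fs^0_\mu(q,\phi)$. As $\phi_0$ decays exponentially, they are bounded by $C\ell^{-1}\|q\|_0\|\phi\|_0$. Let $m\to\infty$, and let $\ell\to\infty$ so slowly that $\ell^3\varepsilon\to0$. Then $\fr(\phi)=o(\|\phi\|_z)$ by \eqref{freeze}, and Lemma~\ref{lem:schur} applies.
\end{proof}

\section{Essential spectrum due to the loss of ellipticity}

The Douglis--Nirenberg symbol of the system is singular at a wave vector $\mathbf k\neq0$ exactly when $-z$ is an eigenvalue of the compression $V_{\mathbf k}$ of $V$ to $\mathbf k^\perp\oplus\CC$. The following is the usual short-wave construction, cf.\ \cite{LH,FLMM}.

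\begin{proposition}\label{prop:reg}
The closure of $\Lambda$ contains $[0,\omr]$.
\end{proposition}

\begin{proof}
Let $x_0\in\overline G$ lie off the axis. Suppose that either $\mathbf k_\varphi=0$, or $\mathbf k_\varphi=1/r(x_0)$ and $\nabla\Omega(x_0)=0$. We claim that $\Re\mu\in\Lambda$ for each eigenvalue $-\mu$ of $V_{\mathbf k}(x_0)$. There are $U_0=(\mathbf k\times a,\theta_0)\ne0$ and $q_0$ such that $(\mu+V)U_0+(\Theta q_0\mathbf k,0)=0$ at $x_0$. Let $n\to\infty$, with $m$ fixed in the first case and $m=n$ in the second. Take a meridional disc of radius $\ell/n$ within distance $C\ell/n$ of $x_0$ and at distance at least $\ell/n$ from $\partial G$. With a rescaled bump function $\chi$ on this disc, put
\[
\psi:=\chi\,{\rm e}^{\ii n(\mathbf k_rr+\mathbf k_3x_3)+\ii m\varphi},\qquad
u:=\Bigl(\frac{\operatorname{curl}(w\psi a)}{\ii nw},\ \theta_0\psi,\ \frac{q_0\psi}{\ii n}\Bigr),
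\]
where $a$ has constant cylindrical components. Then $D^*U=0$, and $|\nabla w|+w_1\le Cnw/\ell$ on the disc. For $\la=\mu-\ii m\Omega(x_0)$ we have $z=\mu+o(1)$ there if $\ell\to\infty$ slowly enough. Hence $\|\cA u\|=o(\|u\|)$, which proves the claim.

If $\mathbf k_\varphi=0$ and $e\perp\mathbf k$ is a meridional unit vector, then $\det(\mu+V_{\mathbf k})=\mu(\mu^2+Me\cdot e)$. The values $M(x)e\cdot e$ fill an interval. It contains $0$, because $M$ has rank at most one at a maximum of $\Pi$. Thus $[0,\max\omega_0]\subset\overline\Lambda$.

On the axis $N^2$ is an eigenvalue of $M$. Off the axis, $\nabla\Omega(x_0)=0$ makes $\nabla\Pi$ and $\nabla\Theta$ parallel, and then
\[
\det(\mu+V_{\mathbf k})=\mu\bigl(\mu^2+4\Omega^2\mathbf k_3^2/|\mathbf k|^2-\nabla_\perp\Pi\cdot\nabla_\perp\Theta\bigr),
\]
where $\nabla_\perp$ is the component of the gradient orthogonal to $\mathbf k$. For $\mathbf k\parallel e_\varphi$ the bracket is $\mu^2+N^2$. Turning $\mathbf k$ from a meridional direction to $e_\varphi$ gives the rest of $[0,\omr]$.
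\end{proof}

\section{Absence of further essential spectrum}

In this section we prove the converse of Theorem~\ref{thm:sing}.

\begin{theorem}\label{thm:upper}
If a $\delta$-sequence exists for some $\delta>\omr$, then $\delta$ is the real part of a surface eigenvalue.
\end{theorem}

\subsection{Multiplier identities and localization}
Let $m\ge1$ and $\sigma:=\Im z$, so that $\nabla\sigma=m\nabla\Omega$. For $\phi\in W_m$ put
\[
E_1:=w\Theta|\nabla\phi/z|^2,\quad E_2:=w_1|\phi|^2,\quad j:=w\Theta|z|^{-2}\Im(\bar\phi\nabla\phi),
\]
and $E=E(\phi):=E_1+E_2$. Note that $|j|\le CE/m$. All multipliers $\chi$ below are real, axisymmetric and Lipschitz.

\begin{lemma}
Up to errors bounded by $C\int(|\chi|/|z|+|\nabla\chi|/m)E$, we have
\begin{align}
\Re\fs(\chi\phi,\phi)&=\Re\la\int\chi E+\int(\chi\nabla\sigma-\sigma\nabla\chi)\cdot j,\label{action}\\
\fs(\chi\phi/\bar z,\phi)&=\int\chi(E_1-E_2).\label{virial}
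\end{align}
\end{lemma}

\begin{proof}
Since $z^{-2}=-|z|^{-2}+O(|z|^{-3})$,
\[
Q=z^{-1}+|z|^{-2}\bigl(2\Omega\,e_3\times{}+re_\varphi\otimes\nabla\Omega\bigr)+O(|z|^{-3}).
\]
The Coriolis term is skew-Hermitian, and $re_\varphi\cdot\nabla\bar\phi=-\ii m\bar\phi$. Using $m|\phi|\le C|\nabla\phi|$, we obtain
\begin{align*}
w\Theta\Re(Q\nabla\phi\cdot\nabla\bar\phi)&=\Re\la\,E_1+\nabla\sigma\cdot j+O(E_1/|z|),\\
w\Theta\Re(\phi\,Q\nabla\chi\cdot\nabla\bar\phi)&=-\sigma\nabla\chi\cdot j+O(|\nabla\chi|E_1/m).
\end{align*}
This gives \eqref{action}. For \eqref{virial} use $Q/\bar z=|z|^{-2}+O(|z|^{-3})$, $z/\bar z=-1+O(1/|z|)$ and $|\nabla(\chi/\bar z)|\le|\nabla\chi|/|z|+Cm|\chi|/|z|^2$.
\end{proof}

\begin{lemma}\label{lem:loc}
Consider a $\delta$-sequence with $m_n\to\infty$, and let $\varrho_n\ge1$. There is a $\delta$-sequence with the same $m_n,\la_n$ whose supports lie in the original ones and, in addition,
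\begin{enumerate}
\item[(i)] in $\{|\sigma|\le2\varrho_n\}$, provided that $\int_{|\sigma|\ge\varrho_n}E\to0$;
\item[(ii)] in meridional discs of radius $d_n$, provided that $|\sigma|\le2\varrho_n$ on the original supports and $m_nd_n/\varrho_n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the product rule,
\begin{equation}\label{comm}
|\fs(q,\chi\phi)-\fs(\chi q,\phi)|\le C\int m^{-1}|z||\nabla\chi|\sqrt{E(q)E(\phi)} .
\end{equation}
Claim (i) follows from \eqref{comm} and \eqref{mult} with a fixed cut-off function of $\sigma/\varrho_n$.

For (ii), take a partition $\sum\chi_i^2=1$ subordinate to discs of radius $d_n$, with bounded overlap and $|\nabla\chi_i|\le C/d_n$. Let $\fr_i:=\fr(\chi_i\phi)$, and choose $q_i$ with $\|q_i\|_z=\fr_i$ and $\fs(q_i,\chi_i\phi)=\fr_i^2$. Summing \eqref{comm} gives
\[
\sum\fr_i^2\le\Bigl|\fs\Bigl(\sum\chi_iq_i,\phi\Bigr)\Bigr|+\frac{C\varrho_n}{md_n}\Bigl(\sum\fr_i^2\Bigr)^{1/2}=o(1)\Bigl(\sum\fr_i^2\Bigr)^{1/2}.
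\]
Thus $\sum\fr_i^2\to0$, while $\sum\|\chi_i\phi\|_z^2\ge1$. One of the functions $\chi_i\phi$, normalized, has the required properties.
\end{proof}

\subsection{Translation of the wave number}

\begin{lemma}\label{lem:shift}
Let $r\nabla\Omega\ne0$ at $x_0\in\overline G$. For no $\delta>\omr$ is there a $\delta$-sequence with $m\to\infty$ whose supports shrink to $x_0$ and for which one of the following holds:
\begin{enumerate}
\item[(i)] $|z|/(m\Pi)\to0$ uniformly on the supports;
\item[(ii)] $|z|/m\to0$ uniformly on the supports, and $x_0\in\partial G\setminus\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose meridional coordinates $(y_1,y_2)$ with $a:=\partial_1\Omega(x_0)\ne0$. We take linear ones in case (i), and ones defined as in Subsection~\ref{sub:freeze} in case (ii). By a diagonal argument, the numbers $\delta$ for which such a sequence exists form a relatively closed subset of $(\omr,\infty)$, and this set is bounded. Suppose it is not empty and let $\delta$ be its maximum. We construct a larger element.

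\smallskip\noindent\textbf{Step 1.}
Let $u:=((\bar z+V^*)^{-1}D\phi,\phi)$, renormalized so that $\|u\|=1$. Let $u_s$ be obtained by replacing $y_1$ with $y_1-s/m$ in the cylindrical components. For bounded $s$, and within distance $O(1/m)$ of the support, this shift turns $\bar z$ into $\bar z+\ii as+o(1)$ and changes $V$ by $o(1)$. By (i) or (ii), it changes $w$, $w_1$, $\Theta$ and the metric coefficients by factors $1+o(1/|z|)$.

Since $|D\phi|\le C|zU|$, shifting the first component of $\cA^*u$ produces an error $o(1)$. In the second component we shift the test function as well. This changes its norm by a bounded factor and produces the error $o(1)\int(w|U||\nabla q/z|+w_1|\phi q|)=o(1)\|q\|_z$. Hence
\begin{equation}\label{shift}
\|(\cA^*+\ii as)u_s\|_-\to0\quad\text{locally uniformly in }s .
\end{equation}

Multiply the components of $u$ by the square roots of their weights, including the volume element, to obtain a unit vector of $L^2(\RR^2,dy)$. The squared modulus of its Fourier transform gives a probability distribution for the first frequency divided by $m$. Along a subsequence these distributions converge to a probability measure $\fm$ on $\RR\cup\{\infty\}$. For
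\[
h(\eta)=h_\infty+\int g(s){\rm e}^{-\ii s\eta}\,ds,
\]
with $g$ bounded and of compact support, put $h[u]:=h_\infty u+\int g(s)u_s\,ds$. Plancherel's theorem and \eqref{shift} give
\begin{equation}\label{calc}
\|h[u]\|\to\|h\|_\fm,\qquad\|\cA^*h[u]-a\,h'[u]\|_-\to0,
\end{equation}
where $\|\cdot\|_\fm$ is the norm of $L^2(\fm)$.

\smallskip\noindent\textbf{Step 2.}
Let $b(\eta):=s_0^{-1}\int_0^{s_0}{\rm e}^{-\ii s\eta}ds$ with $0<s_0\le1$. Denote by $\phi_1$ and $\phi_2$ the last components of $h[u]$ and $(bh)[u]$. Then $\phi_2$ is an average of shifts of $\phi_1$ by at most $s_0/m$. For large $n$ this yields
\[
\Bigl(\int w|m\phi_1/z|^2\Bigr)^{1/2}\le Cs_0\|\phi_1\|_z+C\|\phi_2\|_z,
\]
with $C$ independent of $h$ and $s_0$. Fix $s_0$ small. Then \eqref{garding} gives $\|\phi_1\|_z\le C(\fr(\phi_1)+\|\phi_2\|_z)$. We apply \eqref{equiv} to $h[u]$ and $(bh)[u]$, and pass to the limit by \eqref{calc}. Since $|b|+|b'|\le C/\langle\eta\rangle$ with $\langle\eta\rangle:=\sqrt{1+\eta^2}$, the result is
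\begin{equation}\label{agmon}
\|h\|_\fm\le C\|h'\|_\fm+C\|h/\langle\eta\rangle\|_\fm .
\end{equation}
By uniform approximation of $h$ and $h'$, this holds for all $h\in\CC+C_0^\infty(\RR)$.

\smallskip\noindent\textbf{Step 3.}
Let $\chi\in C_0^\infty(\RR)$ equal $1$ near $0$. Taking $h=1-\chi(\eta/K)$ in \eqref{agmon} and letting $K\to\infty$ shows that $\fm(\{\infty\})=0$. Next take $h={\rm e}^{\beta\psi_K}$, where $\psi_K\uparrow\langle\eta\rangle$ is smooth and constant near infinity, and $|\psi_K'|\le1$. For small $\beta>0$ the term with $h'$ is absorbed by the left side of \eqref{agmon}. So is the contribution of large $|\eta|$ to the last term. Therefore ${\rm e}^{\beta|\eta|}\in L^2(\fm)$.

The functions $h_K:=\chi(\eta/K){\rm e}^{-\beta\eta\operatorname{sgn}a}$ thus have a nonzero limit in $L^2(\fm)$, while $ah_K'+\beta|a|h_K\to0$. By \eqref{calc}, \eqref{equiv}, approximation and a diagonal argument, we obtain a $(\delta+\beta|a|)$-sequence with the same properties of the supports. This contradicts the choice of $\delta$.
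\end{proof}

\subsection{Concentration at a critical latitude}

\begin{lemma}\label{lem:tight}
Consider a $\delta$-sequence with $m\to\infty$ whose supports shrink to $x_0\in\cC$.
\begin{enumerate}
\item[(i)] For every sequence $\varrho_n\to\infty$ we have $\int_{|\sigma|\ge\varrho_n}E\to0$.
\item[(ii)] If the supports lie in boxes $B_\ell$ with $\ell\varepsilon\to0$, then the corresponding numbers $\mu_n$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\nabla\Omega(x_0)=\kappa\nabla\Pi(x_0)$ and put $s:=m\kappa\Pi/\sigma$. On the supports,
\[
\sigma\nabla s=(1-s)\nabla\sigma+o(m).
\]
Fix a large $\varrho$. Let $\psi(\sigma)\in[0,1]$ vanish for $|\sigma|\le\varrho$, equal $1$ for $|\sigma|\ge\varrho^2$, and satisfy $|\sigma\psi'|\le1/\log\varrho$. We use multipliers $\chi=F(s)\psi(\sigma)$, where $F$ is smooth and constant for $|s|\ge1$. For them the left sides of \eqref{action} and \eqref{virial} tend to zero, and the errors are $O(1/\varrho)$.

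Where $|s|\ge1/4$ and $|\sigma|\ge\varrho$ we have $|z|\le Cm\Pi$, and so
\[
E_2\le\frac{C|z|^2}{m^2\Pi}E_1\le C\Pi E_1=o(1)E_1 .
\]
Choose $F\ge0$ with $F=0$ for $|s|\le1/4$ and $F=1$ for $|s|\ge1/2$. Then \eqref{virial} gives
\[
\int_{|s|\ge1/2}\psi E\le C/\varrho+o(1).
\]
Next choose $F>0$ with $F=1/(1-s)$ for $|s|\le1/2$. In
\[
\chi\nabla\sigma-\sigma\nabla\chi=\bigl(\psi\,(F-(1-s)F')-F\sigma\psi'\bigr)\nabla\sigma+o(m),
\]
the factor $F-(1-s)F'$ vanishes for $|s|\le1/2$. Hence \eqref{action} gives $\int\psi E\le C/\log\varrho+o(1)$, which proves (i).

(ii) Suppose that $|\mu_n|\to\infty$ along a subsequence. By (i) and Lemma~\ref{lem:loc}(i) we may assume that $|\sigma|\le2|\mu_n|^{1/2}$ on the supports. There \eqref{zbox} forces $m\Pi\ge c|\mu_n|$. This contradicts Lemma~\ref{lem:shift}(i).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
\textbf{Step 1.}
If $m_n/\la_n\to0$ along a subsequence, then $m/z\to0$ uniformly, which contradicts \eqref{garding}. Hence $|m|\to\infty$ and $|z|\le C|m|$. By complex conjugation we may assume $m>0$. For $\chi=|\sigma|/m$ the flux term in \eqref{action} vanishes identically and the error is $O(1/m)$. Therefore
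\[
\int(|\sigma|/m)E\to0 .
\]
So Lemma~\ref{lem:loc}(i) applies with some $\varrho_n=o(m)$, and then Lemma~\ref{lem:loc}(ii) applies with $d_n=(\varrho_n/m)^{1/2}$. Passing to a subsequence, we obtain a $\delta$-sequence whose supports shrink to a point $x_0\in\overline G$, with $|z|/m\to0$ on them. By \eqref{pointwise}, $r\nabla\Omega\ne0$ at $x_0$. Lemma~\ref{lem:shift} then shows that $x_0\in\cC$.

\smallskip\noindent\textbf{Step 2.}
Now let $\varrho_n\to\infty$ slowly. By Lemmas~\ref{lem:tight}(i) and~\ref{lem:loc}, we may assume that the supports lie in $\{|\sigma|\le2\varrho_n\}$ and in discs of radius $\varrho_n^2/m$. By Lemma~\ref{lem:shift}(i) they contain points with $m\Pi\le C\varrho_n$. So they lie in boxes $B_{\ell/2}$ with $\ell=C\varrho_n^2$, and $\ell^3\varepsilon\to0$ if $\varrho_n$ grows slowly enough. By Lemma~\ref{lem:tight}(ii) we may assume that $\mu_n\to\mu$, where $\Re\mu=\delta$.

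\smallskip\noindent\textbf{Step 3.}
Suppose that $\mu$ is not a surface eigenvalue at $(x_0,\xi)$ for any $\xi$. Let $\hat\phi(\xi,\cdot)$ be the Fourier transform of $\phi$ in $X$, and let $\langle\cdot,\cdot\rangle_\xi$ be the fibre of the inner product belonging to $\|\cdot\|_0$. By \eqref{pointwise} there is $\xi_0$ such that
\begin{equation}\label{largexi}
\Re\fs_{\xi,\mu_n}(\hat\phi,\hat\phi)\ge c\langle\hat\phi,\hat\phi\rangle_\xi,\qquad|\xi|>\xi_0 .
\end{equation}
For these $\xi$ put $\hat q:=\hat\phi$. For $|\xi|\le\xi_0$ and large $n$, the forms $\fs_{\xi,\mu_n}$ are uniformly invertible by Lemma~\ref{lem:half}. There we define $\hat q\in\cW$ by $\fs_{\xi,\mu_n}(\hat q,\cdot)=\langle\hat\phi,\cdot\rangle_\xi$. The norm of $\cW$ dominates the fibre norm for these $\xi$, so
\[
\|q\|_0\le C\|\phi\|_0,\qquad\Re\fs^0_{\mu_n}(q,\phi)\ge c\|\phi\|_0^2 .
\]
Cutting $q$ off to $B_\ell$ and using \eqref{freeze}, we obtain $\fr(\phi)\ge c$, a contradiction.\qed

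\begin{corollary}\label{cor:inter}
Every $\delta\in(\omr,\oms)$ is the real part of a surface eigenvalue.
\end{corollary}

\begin{proof}
Choose $x_0\in\cC$ for which the set $Z$ of pairs $(\xi,\mu)$, with $\mu$ a surface eigenvalue at $(x_0,\xi)$ and $\Re\mu\ge\delta$, is not empty. By Lemma~\ref{lem:half}, $Z$ is closed. On $Z$ the real part of $\mu$ is bounded, and $\xi$ is bounded as in \eqref{largexi}. If $\Im\mu$ were unbounded, a diagonal choice among the functions in the proof of Theorem~\ref{thm:sing} would contradict Lemma~\ref{lem:tight}(ii). Hence $Z$ is compact. At a point of $Z$ with maximal $\xi$ we have $\Re\mu=\delta$, because surface eigenvalues persist under small changes of $\xi$.
\end{proof}

\section{Absence and presence of surface eigenvalues}

The first result covers the equator. Its proof uses Howard's substitution \cite{How}.

\begin{proposition}\label{prop:equator}
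If $f=0$, $N^2\ge0$ and $M\ge0$ at $x_0\in\cC$, then $x_0$ carries no surface eigenvalue.
\end{proposition}

\begin{proof}
Write $z=\ii St$, so that $t'=1$ and $\Im t$ is a nonzero constant. By \eqref{MR}, $J:=(N^2+\xi^2(\zeta^2+P))/S^2\ge0$, and \eqref{ode} becomes
\[
(y^{-\alpha}\psi')'=y^{-\alpha}\Bigl(k^2-\frac J{t^2}-\frac{\alpha\zeta}{Syt}\Bigr)\psi .
\]
After complex conjugation, if necessary, $\Im t>0$. For an eigenfunction $\psi=t^a\phi$ with $a\in\RR$, integration by parts gives
\begin{multline*}
\int y^{-\alpha}t^{2a}(|\phi'|^2+k^2|\phi|^2)\\
=\alpha\Bigl(\frac\zeta S-a\Bigr)\int y^{-\alpha-1}t^{2a-1}|\phi|^2+\bigl(J-a(1-a)\bigr)\int y^{-\alpha}t^{2a-2}|\phi|^2 .
\end{multline*}
If $J\ge1/4$, take $a=1/2$. The imaginary part is then positive on the left and nonpositive on the right. If $J<1/4$, take $a\in[0,1/2)$ with $a(1-a)=J$. The first two integrals are nonzero, with arguments in $[0,2a\pi]$ and in $((2a-1)\pi,0)$, respectively. So their quotient is not real. Both cases are contradictory.
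\end{proof}

For $f\ne0$ the situation is different.

\begin{theorem}\label{thm:unstable}
For every $K>0$ there is $\eta=\eta(K,\alpha)>0$ with the following property. If at $x_0\in\cC$
\begin{equation}\label{cond}
f\ne0,\qquad|\zeta|\le K|f|,\qquad0\le P\le\min\{K|fS|,\eta f^2\},
\end{equation}
then $M(x_0)\ge0$, and $x_0$ carries a surface eigenvalue with positive real part.
\end{theorem}

By \eqref{MR}, $M(x_0)\ge0$ follows from $P\ge0$. Complex conjugation of \eqref{ode} replaces $(\mu,S,\zeta)$ by $(\bar\mu,-S,-\zeta)$, so we may assume $S>0$. Put $\omega_1:=(f^2+\xi^2\zeta^2/k^2)^{1/2}$ and $l:=|f|(kS\omega_1)^{-1/2}$. With $y=lx$, $\mu=-\ii Slb$ and $t:=x-b$, equation \eqref{ode} becomes
\begin{equation}\label{scaled}
\psi''-\Bigl(\frac\alpha x+\frac2{t(1-ht^2)}\Bigr)\psi'
+\Bigl(\frac{t^2(1-\kappa ht^2)}{(1-ht^2)^2}-\frac{p+\alpha\beta t/x}{1-ht^2}\Bigr)\psi=0,
\end{equation}
where
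\begin{equation}\label{param}
h=\frac S{k\omega_1},\qquad\kappa=\frac{f^2}{\omega_1^2},\qquad\beta=\frac\zeta{k\omega_1},\qquad p=\frac{kP}{S\omega_1}+\beta .
\end{equation}
The condition $\Re\mu>0$ means $\Im b>0$. We first treat $h=0$.

\begin{lemma}\label{lem:model}
Let $h=0$ and $p,\beta\in\RR$. Consider the numbers $b$ with $\Im b>0$ for which the solution of \eqref{scaled} with exponent $\alpha+1$ at $0$ decays exponentially as $x\to+\infty$. The set of these numbers has an isolated point.
\end{lemma}

\begin{proof}
For $\psi=x^{\alpha/2}t\,\phi$ the equation reads
\[
\phi''+\Bigl(t^2-p-\frac{\alpha\beta t}x-\frac{\alpha(\alpha+2)}{4x^2}-\frac2{t^2}-\frac\alpha{xt}\Bigr)\phi=0 .
\]
Let $b=b_0+s/b_0$, where $b_0\to+\infty$ and $s$ lies in a compact subset of the open upper half-plane.

\smallskip\noindent\textbf{Step 1.}
Fix a large $L$. On $I_-:=[L/b_0,b_0-L]$ and $I_+:=[b_0+L,\infty)$ put
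\[
\vartheta:=\frac{t^2}2-\frac p2\log(\pm t)-\frac{\alpha\beta}2\log\frac x{b_0},\qquad
Z_1:=\frac{{\rm e}^{-\ii\vartheta}}{\sqrt{\pm\vartheta'}},\quad Z_2:=\frac{{\rm e}^{\ii\vartheta}}{\sqrt{\pm\vartheta'}},
\]
the sign being that of the interval. There $\vartheta'=t(1+O(1/L))$, and $Z_1,Z_2$ solve an equation whose potential differs from ours by $O(x^{-2}+|t|^{-2})$. For large $b_0$,
\[
\int_{I_\pm}(x^{-2}+|t|^{-2})|t|^{-1}dx\le C/L .
\]
Moreover, $\Im\vartheta$ is bounded on $I_-$, and on $I_+$ it decreases linearly up to a bounded term. We apply variation of constants, as in \cite[Chapter~6]{Olv}. On $I_-$, the coefficient vector of $(\phi,\phi')$ with respect to $(Z_i,Z_i')$ changes by a relative amount $O(1/L)$. On $I_+$, the decaying solution $\phi_\infty\sim Z_1$ is holomorphic in $s$ and agrees with $Z_1$, together with its derivative, up to factors $1+O(1/L)$.

\smallskip\noindent\textbf{Step 2.}
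Since $\Im b>0$, we may pass from $I_+$ to $I_-$ along a semicircle in the lower $t$-half-plane. There the equation converges to
\[
\phi''+(t^2-p-2/t^2)\phi=0 .
\]
Let $\phi_*$ be the solution of this equation which is asymptotic to the limit of $Z_1$ as $t\to+\infty$. Let $(A,B)$ be its coefficients with respect to the limits of $Z_1,Z_2$ as $t\to-\infty$. The exponents at $t=0$ are $-1$ and $2$ and the potential is even, so there is a basis of real meromorphic solutions. Hence $\Im(\bar\phi_*\phi_*')$ has the same value on both half-axes, that is,
\[
|B|^2=|A|^2+1 .
\]
The solution $\phi_*$ is recessive in the fourth quadrant. If $A=0$, it would also be recessive in the third. This is impossible, since these two recessive solutions behave like ${\rm e}^{\mp\ii t^2/2}$, times powers of $t$, on the negative imaginary axis. Thus $0<|A|<|B|$. Letting first $b_0\to\infty$ and then $L\to\infty$, we find that the coefficients of $\phi_\infty$ at $x=b_0/2$ tend to $(A,B)$.

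\smallskip\noindent\textbf{Step 3.}
In the variable $X=b_0x$, the solution $\phi_0=X^{1+\alpha/2}(1+O(X))$ converges to a nonzero real solution of
\[
\phi_{XX}+\Bigl(1+\frac{\alpha\beta}X-\frac{\alpha(\alpha+2)}{4X^2}\Bigr)\phi=0 .
\]
As $X\to\infty$, the limit is asymptotic to a multiple of $\cos(X+\frac{\alpha\beta}2\log X+\vartheta_0)$ with $\vartheta_0\in\RR$, and this relation may be differentiated. For fixed $X$,
\[
\vartheta=s+\vartheta_1-X-\tfrac{\alpha\beta}2\log X+o(1),\qquad
\vartheta_1:=\tfrac12b_0^2+(\alpha\beta-\tfrac p2)\log b_0 .
\]
Let $b_0\to\infty$ through values with $\vartheta_0+\vartheta_1\in2\pi\mathbb Z$. After a normalization independent of $s$, the coefficients of $\phi_0$ at $x=b_0/2$ then tend to $({\rm e}^{\ii s},{\rm e}^{-\ii s})$.

The Wronskian of $\phi_0$ and $\phi_\infty$ therefore converges, locally uniformly in $s$, to a nonzero multiple of $B{\rm e}^{\ii s}-A{\rm e}^{-\ii s}$. This function has zeros with $\Im s=\frac12\log|B/A|>0$. Hurwitz's theorem completes the proof.
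\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
Let $(p,\beta,\kappa)$ range over the compact set
\begin{equation}\label{compact}
|p|\le2K,\qquad|\beta|\le K,\qquad(1+K^2)^{-1}\le\kappa\le1 .
\end{equation}
Let $0\le h\le1$, and let $b$ lie in a compact subset of the open upper half-plane. In the sector $-\pi/4\le\arg x\le0$ we have $\Im t<0$, so \eqref{scaled} has no singular point there except $0$. On the ray $x={\rm e}^{-\ii\pi/4}X$, $X\ge X_0$, the equation reads
\[
\psi_{XX}+O(1/X)\psi_X=\mathcal Q\psi,\qquad
\mathcal Q=X^2\,\frac{1+\ii\kappa hX^2}{(1+\ii hX^2)^2}\bigl(1+O(1/X)\bigr),
\]
uniformly in all parameters. The argument of the fraction lies in $[-\pi+c,0]$. For large $X_0$ we thus have $|\mathcal Q|\ge c$, and the values of $\mathcal Q$ lie, together with $1$, in a fixed sector of opening less than $\pi$. After multiplication by a unimodular constant, the form of the equation is therefore uniformly coercive for the energy $\int_{X_0}^\infty(|\psi_X|^2+|\mathcal Q||\psi|^2)$.

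By the Lax--Milgram lemma there is a unique solution $\psi_\infty$ of finite energy which equals $1$ at $X_0$. It is holomorphic in $b$ and its energy is uniformly bounded. By weak compactness and uniqueness, it depends continuously on all parameters in $C^1_{\rm loc}$, including at $h=0$. It is the solution recessive on the ray. For $h=0$ it is therefore the decaying solution of Lemma~\ref{lem:model}. For $h>0$ it behaves like $\exp(-x\sqrt{\kappa/h})$ times a power of $x$ in the whole sector, so it also decays on the real axis.

The solution with exponent $\alpha+1$ at $0$ depends holomorphically on all parameters. By Lemma~\ref{lem:model}, Hurwitz's theorem and the compactness of \eqref{compact}, there is $h_0>0$ such that its Wronskian with $\psi_\infty$ has a zero with $\Im b>0$ whenever $h\le h_0$.

Finally, put $\eta:=Kh_0$ and choose $\xi$ so that $k=\max\{1,S/(h_0|f|)\}$. Since $\omega_1\ge|f|$, the conditions \eqref{cond} imply that the numbers \eqref{param} satisfy \eqref{compact} and $h\le h_0$.
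\end{proof}

\section{Main result: description of the essential spectrum\\ and stability criteria}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:A} be satisfied. Put $\omega:=\max\{\omr,\oms\}$, where $\omr$ is defined by \eqref{omr} and $\oms$ by the eigenvalues of \eqref{ode}. Then
\[
r_{\rm ess}(T(t))={\rm e}^{\omega t},\qquad t>0 .
\]
If $\Omega$ has no zeros on $\overline G$, then for all $t>0$ outside a countable set
\[
\sess(T(t))=\bigl\{\la\in\CC:\ {\rm e}^{-\omega t}\le|\la|\le{\rm e}^{\omega t}\bigr\}.
\]
\end{theorem}

\begin{proof}
It suffices to consider $T_0$. Let $\delta>\omega$. By Theorem~\ref{thm:upper} and Lemma~\ref{lem:schur}, the inverses $\cA_m(\la)^{-1}$ exist and are uniformly bounded when $\Re\la\ge\delta$ and $|m|+|\la|$ is large; for $\Re\la\ge\|V\|+1$ this is immediate. To the remaining finitely many $m$ we apply the analytic Fredholm theorem. It follows that the spectrum of the generator of $T_0$ in $\{\Re\la\ge\delta\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary invariant subspace the resolvent is bounded in this half-plane.

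The Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN} states that a $C_0$-semigroup on a Hilbert space decays exponentially if the resolvent of its generator exists and is bounded in the right half-plane. Applied to ${\rm e}^{-\delta t}T_0(t)$ on that subspace, it gives $r_{\rm ess}(T_0(t))\le{\rm e}^{\delta t}$.

The reflection $\varphi\mapsto-\varphi$, combined with a change of sign of $v_r$ and $v_3$, intertwines $T_0(t)$ and $T_0(-t)$. So $\sess(T_0(t))$ is invariant under $\la\mapsto1/\la$, and it is contained in the annulus.

Conversely, $[0,\omega]\subset\overline\Lambda$ by Proposition~\ref{prop:reg}, Corollary~\ref{cor:inter} and Theorem~\ref{thm:sing}. Let $\mu$, $x$ and $u_m$ be as in the definition of $\Lambda$, and put $\la_m:=\mu-\ii m\Omega(x)$. The vectors $u_m$ are orthonormal and $(T_0(t)-{\rm e}^{t\la_m})u_m\to0$. Hence all limit points of the sequence ${\rm e}^{t\la_m}$ belong to $\sess(T_0(t))$. This proves the formula for the radius. If $t\Omega(x)\notin2\pi\mathbb Q$, these limit points fill the circle of radius ${\rm e}^{t\Re\mu}$. Applying this to a countable dense subset of $\Lambda$ proves the second claim.
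\end{proof}

\begin{corollary}\label{cor:main}
Let Assumption~\ref{ass:A} be satisfied.
\begin{enumerate}
\item[(i)] There is $u\in\cH$ with $\limsup_{t\to\infty}t^{-1}\log\|T(t)u\|\ge\omega$. If $\omega=0$ and the generator of $T$ has no eigenvalue with positive real part, then $\|T(t)\|\le C_\delta{\rm e}^{\delta t}$ for all $\delta,t>0$.
\item[(ii)] Suppose that $N^2\ge0$ on $\overline G$ and $f=0$ on $\cC$. Then $\omega=0$ if and only if the Solberg--H{\o}iland criterion $M\ge0$ holds on $\overline G$.
\item[(iii)] If \eqref{cond} holds for some $K$ at one point of $\cC$, then $\omega>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim of (i) follows from $\|T(t)\|\ge{\rm e}^{\omega t}$ and the uniform boundedness principle. The second holds because a growth bound which exceeds the essential growth bound is the real part of an eigenvalue of the generator \cite[Corollary IV.2.11]{EN}. Claim (ii) follows from \eqref{omr} and Proposition~\ref{prop:equator}, and (iii) from Theorem~\ref{thm:unstable}.
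\end{proof}

\begin{example}
Let the star be isentropic, that is, let $\Theta$ be constant. Then $N^2=0$, and $f=0$ on $\cC$ by \eqref{wind}. Moreover, $M=r^{-3}\partial_r(r^4\Omega^2)\,e_r\otimes e_r$. So the essential spectrum of $T(t)$ lies on the unit circle if and only if Rayleigh's criterion $\partial_r(r^4\Omega^2)\ge0$ holds. In that case every exponential instability, axisymmetric or not, is due to a normal mode.

Corollary~\ref{cor:main}(ii) also covers stably stratified spheroidal stars with equatorial symmetry whose surface angular velocity has no stationary point between the poles and the equator.
\end{example}

The next example shows that the singular part can be unstable while the regular part is not.

\begin{example}\label{ex:shell}
Let $1<\alpha<5$. Let $\Pi_0$ be the Lane--Emden function, the radial solution of $\Delta\Pi_0+(\Pi_0)_+^\alpha=0$ with $\Pi_0(0)=1$. It is strictly decreasing and changes sign. Fix a larger concentric ball $B$ around $\{\Pi_0\ge0\}$. For a fixed large $A$ and small $\epsilon,\kappa>0$, we look for a star with
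\[
\Omega^2=\epsilon(1+\kappa\Pi),\qquad\Theta=1-\epsilon\kappa\bigl(A\Pi+\tfrac12r^2\bigr).
\]
Then \eqref{equil} follows by taking the gradient of
\[
\Pi-\tfrac\epsilon2\bigl(\kappa A\Pi^2+(1+\kappa\Pi)r^2\bigr)=1+\cN\rho-(\cN\rho)(0),\qquad\rho=\Pi_+^\alpha/\Theta .
\]
We solve this equation by the implicit function theorem, in the manner of Lichtenstein, cf.\ \cite{JM}. We work with axisymmetric functions in $C(\overline B)$ that are even in $x_3$.

The linearization at $\epsilon=0$, $\Pi=\Pi_0$ is the identity plus a compact operator. An element of its kernel extends to a bounded solution of $\Delta u+\alpha(\Pi_0)_+^{\alpha-1}u=0$ on $\RR^3$ with $u(0)=0$. Its radial part vanishes by uniqueness for the initial value problem, and spherical harmonics of odd degree are absent by symmetry. Components of degree at least two decay at infinity. They vanish by Sturm comparison with the positive solution $-\Pi_0'$ of the equation of degree one. Hence a solution $\Pi$ exists for all small $\epsilon,\kappa$. Two applications of the regularity of $\cN$ show that $\Pi\to\Pi_0$ in $C^2(\overline B)$ as $\epsilon\to0$. So Assumption~\ref{ass:A} holds with $G=\{\Pi>0\}$, and $|\nabla\Pi|\ge c|x|$ with $c$ independent of $A$. We take $A\ge2/c$.

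For this star
\begin{gather*}
M=\epsilon\bigl(\kappa A\,\nabla\Pi\otimes\nabla\Pi+\kappa r(\nabla\Pi\otimes e_r+e_r\otimes\nabla\Pi)+4(1+\kappa\Pi)e_r\otimes e_r\bigr),\\
N^2=\epsilon\kappa\bigl(A|\nabla\Pi|^2+r\partial_r\Pi\bigr)\ge\tfrac12\epsilon\kappa A|\nabla\Pi|^2,\qquad
|r\nabla\Omega|^2\le C\epsilon\kappa^2|\nabla\Pi|^2 .
\end{gather*}
For small $\kappa$ we have $M\ge0$ and $N^2\ge0$, so $\omr=0$. The Richardson number $N^2/|r\nabla\Omega|^2$ is at least $c/\kappa$ throughout the star.

On the other hand, $\Omega$ is constant on $\partial G$, and every surface point except the poles belongs to $\cC$. At latitude $\pi/4$,
\[
|f|\asymp\sqrt\epsilon,\qquad|\zeta|\le C\sqrt\epsilon,\qquad|S|\asymp\kappa\sqrt\epsilon,\qquad0\le P\le C\epsilon\kappa .
\]
Thus \eqref{cond} holds with a fixed $K$ once $\kappa$ is small. For all sufficiently small $\epsilon,\kappa>0$ we conclude that
\[
\omr=0<\oms,
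\]
and the star has finite-energy perturbations which grow exponentially.
\end{example}

\begin{remark}
The results concern the linearized equations, and Assumption~\ref{ass:A} excludes models in which $N^2$ is unbounded at the surface. The growth in Example~\ref{ex:shell} comes from the essential spectrum of the group; we do not claim that it is realized by normal modes. Condition \eqref{cond} is only sufficient, and we have not determined all values of $(f,\zeta,S,P)$ for which \eqref{ode} has an eigenvalue.
\end{remark}

{\small
\begin{thebibliography}{99}
\bibitem{ALMS} F.~V. Atkinson, H. Langer, R. Mennicken and A.~A. Shkalikov, The essential spectrum of some matrix operators, \emph{Math. Nachr.} 167 (1994), 5--20.
\bibitem{BR} C. Baruteau and M. Rieutord, Inertial waves in a differentially rotating spherical shell, \emph{J. Fluid Mech.} 719 (2013), 47--81.
\bibitem{Bey} H.~R. Beyer, A framework for perturbations and stability of differentially rotating stars, \emph{Proc. R. Soc. Lond. A} 458 (2002), 359--380.
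\bibitem{Cow} T.~G. Cowling, The condition for turbulence in rotating stars, \emph{Astrophys. J.} 114 (1951), 272--286.
\bibitem{HHI} M.~V. de Hoop, S. Holman and A. Iantchenko, Characterization of the spectra of rotating truncated gas planets and inertia-gravity modes, arXiv:2503.05428.
\bibitem{DS} J. Dyson and B.~F. Schutz, Perturbations and stability of rotating stars. I. Completeness of normal modes, \emph{Proc. R. Soc. Lond. A} 368 (1979), 389--410.
\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.
\bibitem{FLMM} M. Faierman, A. Lifschitz, R. Mennicken and M. M\"oller, On the essential spectrum of a differentially rotating star, \emph{Z. Angew. Math. Mech.} 79 (1999), 739--755.
\bibitem{FM} M. Faierman and M. M\"oller, On the essential spectrum of a differentially rotating star in the axisymmetric case, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 130 (2000).
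\bibitem{GGK} I. Gohberg, S. Goldberg and M.~A. Kaashoek, \emph{Classes of Linear Operators, Vol.~I}, Birkh\"auser, 1990.
\bibitem{How} L.~N. Howard, Note on a paper of John W. Miles, \emph{J. Fluid Mech.} 10 (1961), 509--512.
\bibitem{Ibr} O.~O. Ibrogimov, Essential spectrum of non-self-adjoint singular matrix differential operators, arXiv:1612.05193.
\bibitem{ILLT} O.~O. Ibrogimov, H. Langer, M. Langer and C. Tretter, Essential spectrum of systems of singular differential equations, \emph{Acta Sci. Math. (Szeged)} 79 (2013), 423--465.
\bibitem{IST} O.~O. Ibrogimov, P. Siegl and C. Tretter, Analysis of the essential spectrum of singular matrix differential operators, \emph{J. Differential Equations} 260 (2016), 3881--3926.
\bibitem{JM} J. Jang and T. Makino, On slowly rotating axisymmetric solutions of the Euler--Poisson equations, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 873--900.
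\bibitem{LH} A. Lifschitz and E. Hameiri, Local stability conditions in fluid dynamics, \emph{Phys. Fluids A} 3 (1991), 2644--2651.
\bibitem{LL} A. Lifschitz and N. Lebovitz, Local hydrodynamic instability of rotating stars, \emph{Astrophys. J.} 408 (1993), 603--614.
\bibitem{LW} Z. Lin and Y. Wang, Stability of rotating gaseous stars, arXiv:2209.00171.
\bibitem{Mak} T. Makino, On the essential spectrum of adiabatic stellar oscillations, arXiv:2504.00284.
\bibitem{NGG} R. Narayan, P. Goldreich and J. Goodman, Physics of modes in a differentially rotating system: analysis of the shearing sheet, \emph{Mon. Not. R. Astron. Soc.} 228 (1987), 1--41.
\bibitem{Olv} F.~W.~J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{PMS} R. Plougonven, D.~J. Muraki and C. Snyder, A baroclinic instability that couples balanced motions and gravity waves, \emph{J. Atmos. Sci.} 62 (2005), 1545--1559.
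\bibitem{Shv} R. Shvydkoy, The essential spectrum of advective equations, \emph{Comm. Math. Phys.} 265 (2006), 507--545.
\bibitem{Tas} J.-L. Tassoul, \emph{Theory of Rotating Stars}, Princeton University Press, 1978.
\bibitem{Vis} M.~M. Vishik, Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, \emph{J. Math. Pures Appl.} 75 (1996), 531--557.
\end{thebibliography}
}

\end{document}
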